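\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Po}{\mathcal P}
\newcommand{\bH}{\mathbf H}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Global solutions to NLS with growing or rough initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic NLS on the line through the entropy of canonical systems. Smooth data of growth $|x|^\beta$, $\beta<1$, have unique global smooth solutions of sublinear growth, and this fails for $\beta=1$. Modulo a time-dependent phase, the flow extends continuously to a space that contains every $q_0$ with $\int|q_0|^2(1+x^2)^{-1}dx<\infty$, in particular every bounded function. The same space contains all Hamiltonians of finite entropy, a class half a derivative below the scaling threshold.
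\end{abstract}

\maketitle

\section{Introduction}

Consider the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iq_t=-q_{xx}+2|q|^2q,\qquad q|_{t=0}=q_0,\qquad x,t\in\R .
\end{equation}
Its Cauchy problem is well understood for decaying data. The Schwartz class is preserved \cite{FT}, and so is $L^2(\R)$ \cite{Ts}. Conservation laws in $H^s(\R)$, $s>-\frac12$, were found in \cite{KT,KVZ}, and Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness in that range. The exponent $-\frac12$ is the scaling threshold, and norm inflation occurs for $s\le-\frac12$ \cite{CCT,Ki}. Nevertheless, Bessonov and Denisov \cite{BD} showed that a conserved spectral quantity, the entropy, controls the $H^{-1}$-norm of an $L^2$-solution, with constants depending on its mass. This raises the question whether there is a flow at the level of the entropy.

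Less is known without decay, because the conserved quantities are then infinite; see \cite{DSS}. Kotani, Wang, Xu and Zhang \cite{KWXZ} recently obtained global solutions for $q_0\in W^{5,\infty}(\R)$, for both signs of the nonlinearity. Our first theorem allows growth, up to the optimal exponent.

\begin{Thm}\label{t1}
Let $0\le\beta<1$ and let $q_0\in C^\infty(\R)$ satisfy
\begin{equation}\label{sym}
|q_0^{(j)}(x)|\le C_j\jx^{\beta(j+1)},\qquad j\ge0 .
\end{equation}
Then \eqref{nls} has a solution $q\in C^\infty(\R^2)$, and there is $\beta'<1$ such that
\[
|\partial_x^jq(x,t)|\le C(j,t_0)\jx^{\beta'(j+1)},\qquad j\ge0,\quad |t|\le t_0<\infty .
\]
It is the only smooth solution that is $O(\jx)$ on every strip $|t|\le t_0$. For $q_0(x)=x$ there is no global smooth solution with the latter property.
\end{Thm}

For rough data one has to give up the phase. Already for a Dirac mass, \eqref{nls} is ill-posed because the phase diverges \cite{KPV}, although the associated geometric flow can be continued through such singularities \cite{BV}. Given a smooth solution $q$, put $Q=\sm0{\bar q}q0$ and solve
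\[
F_x=QF,\qquad F_t=i\sigma_3(Q^2-Q_x)F,\qquad F(0,0)\in SU(1,1).
\]
We call $H=F^*F$ the \emph{Hamiltonian} of $q$. The function $H(\cdot,t)$ determines $q(\cdot,t)$ up to a constant unimodular factor. Indeed, it determines $F$ up to a left factor $e^{i\theta(x)\sigma_3}$, and $\theta'=0$ because $Q$ is off-diagonal. The matrix $S=\sigma_3H$ solves $2iS_t=SS_{xx}-S_{xx}S$, the Schr\"odinger map equation into the hyperbolic plane; cf.\ \cite{ZT}. The critical space for that equation is $\dot H^{1/2}$.

\begin{Thm}\label{t2}
Let $q_n$ be Schwartz solutions of NLS with Hamiltonians $H_n$. Assume one of the following:
\begin{itemize}
\item[(a)] $F_n(0,0)=I$ and $q_n(\cdot,0)\to q_0$ in $L^2(\R,\jx^{-2}dx)$;
\item[(b)] $H_n(\cdot,0)-H_0\to0$ in $L^2(\R)$, where $H_0-I\in L^2(\R)$.
\end{itemize}
Then, for every $t\in\R$, $H_n(\cdot,t)$ converges in measure on bounded intervals. The limit has determinant $1$ and depends only on $t$ and on $q_0$, respectively $H_0$.
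\end{Thm}

Case (a) covers all bounded data, with no smoothness assumption. Case (b) corresponds to regularity $H^{-1}$ for $q$. Both follow from the next result. The metric space $\X$ in it consists of the canonical systems for which certain integrals of the local entropy converge; it is defined in Section~\ref{s3}.

\begin{Thm}\label{t3}
The Hamiltonians of Schwartz potentials are dense in $\X$, and the NLS flow extends from them to a continuous group action $\Phi:\R\times\X\to\X$. The system $\Phi_t\bH$ is the unique $t$-evolution of $\bH$ in the sense of \eqref{evol}. The space $\X$ contains the data of Theorem~\ref{t2}, and every Hamiltonian with $\det H=1$ and finite entropy, that is, with
\begin{equation}\label{Kt}
\widetilde\K(H)=\sum_{k\in\mathbb Z}\Bigl(\det\int_k^{k+2}H\,dx-4\Bigr)<\infty .
\end{equation}
\end{Thm}

The sum \eqref{Kt} is the quantity studied in \cite{BD}. For rough data, our solutions are limits of smooth ones and have the spectral characterization \eqref{evol}. We do not prove that they satisfy a differential equation in the sense of distributions. We do not treat the focusing equation or white noise data; for white noise on the circle, see \cite{WN}.

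The main point is that entropy at frequency $R$ travels with speed $O(R)$, however large or rough the solution is. We deduce this from a comparison principle: the positive part of the difference between the growth rates of a Weyl solution at two points of space-time is, up to a logarithm, subharmonic across the spectrum. The same principle gives uniqueness.

Several ideas are borrowed. Describing an integrable flow by an entire matrix function acting on Weyl functions goes back to \cite{SW} and is the viewpoint of Remling \cite{Re2}; \cite{KWXZ} also builds on \cite{SW}. Splitting a Green's function into an entire function and a Cauchy integral is modelled on the proof of de Branges' ordering theorem \cite{dB}. Section~\ref{s6} uses Weyl asymptotics near the real axis, as does \cite{KWXZ}, and an approximate form of Marchenko's compactness argument for reflectionless potentials \cite{Ma}.

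\medskip
\noindent{\bf Notation}
\begin{itemize}
\item $\sigma_3=\diag(1,-1)$, $\jx=(1+x^2)^{1/2}$, and $e_1,e_2$ is the standard basis of $\C^2$. For $\zeta\in\C^2$ we put $[\zeta]=|\zeta_1|^2-|\zeta_2|^2$.
\item The spectral parameter is $\lambda=s+iy$, and $\ell=\ell(\lambda)=\log\frac{2+|\lambda|^2}{|y|}>1$. A \emph{cone} is a set $\{|s|\le Ay\}$.
\item $\Po_\lambda[v]=\frac y\pi\int_\R v(\sigma)|\sigma-\lambda|^{-2}d\sigma$ is the Poisson integral. Real functions on $\C_+$ are extended evenly to $\C_-$.
\item In Sections 2--5, unmarked constants $C$ and those in $O(\cdot)$ are absolute.
\end{itemize}

\section{Preliminaries}

\subsection{Canonical systems}
Let $H=\sm h{\bar k}kh$ be a locally integrable function of $\tau\in\R$ with $h>0$ and $h\ge|k|$. It defines the canonical system $i\sigma_3\psi'=\lambda H\psi$. A constant unitary conjugation brings it to the real form used in \cite{BD,Re}. For $y>0$,
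\begin{equation}\label{mono}
[\psi]'=2y\,\psi^*H\psi\ge2y\sqrt{\det H}\,\bigl|[\psi]\bigr| .
\end{equation}
By a \emph{system} $\bH$ we mean such an $H$ together with an antiderivative $x(\tau)$ of $\sqrt{\det H}$ for which $x(\pm\infty)=\pm\infty$, up to a change of the variable $\tau$. If $\det H=1$, we take $x=\tau$. The increment of $x$ over an interval $I$ is denoted by $|I|$. All but countably many values of $x$ are attained at a single $\tau$. We call these values \emph{regular} and use them to name points. The transfer matrix from $x'$ to $x$ is $T(x,x';\lambda)$.

We use three standard facts \cite[Chapters 3--5]{Re}.
\begin{itemize}
\item[(C1)] For $y>0$ there are Weyl solutions $\psi_\pm$ with $[\psi_-]>0$ and $[\psi_+]<0$ everywhere, and $[\psi_-(\tau)]=2y\int_{-\infty}^\tau\psi_-^*H\psi_-$. Every solution with $[\psi]\ge0$ on a left half-line is a multiple of $\psi_-$, and symmetrically for $\psi_+$. At a given point they span the lines through $(1,m_-)$ and $(m_+,1)$, where $m_\pm$ are analytic in $\C_+$ and $|m_\pm|<1$.
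\item[(C2)] The transfer matrix of an interval $I$ has exponential type $|I|$.
\item[(C3)] Hamiltonians with $h=1$ form a weak-$*$ compact set, and weak-$*$ convergence implies locally uniform convergence of transfer matrices. On each half-line, the map from $H$ to its Weyl function is a homeomorphism onto its range, for locally uniform convergence in $\C_+$.
\end{itemize}
By (C1), if the transfer matrices of systems converge to those of a system, then the Weyl lines converge as well.

\subsection{Links between Weyl functions}
A \emph{pair} consists of two analytic functions $m_\pm$ on $\C_+$ with $|m_\pm|<1$, viewed as the lines through $\psi_-=(1,m_-)$ and $\psi_+=(m_+,1)$. The group $SU(1,1)$ acts on pairs by changes of frame. We call a frame \emph{normalized} if $m_-(i)=0$. The projection onto $\psi_-$ along $\psi_+$ is
\begin{equation}\label{Pi}
\Pi=\frac1{1-m_+m_-}\begin{pmatrix}1&-m_+\\m_-&-m_+m_-\end{pmatrix}.
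\end{equation}
A \emph{link} from one pair to another is an entire matrix function $\Theta$ that lies in $SU(1,1)$ on $\R$ and maps the two lines of the first pair to the corresponding lines of the second. Thus $\det\Theta=1$ and $\Theta(\bar\lambda)^*=\sigma_3\Theta(\lambda)^{-1}\sigma_3$. Its \emph{gain} is
\[
f(\lambda)=\log\frac{[\Theta\psi_-]}{[\psi_-]},\qquad\lambda\in\C_+ .
\]
The gain does not depend on the frames, and it is additive under composition. The following lemma is the comparison principle.

\begin{Lem}\label{link}
Let $\Theta$ be a link with gain $f$, written in normalized frames.
\begin{itemize}
\item[(a)] We have $\log\|\Theta\|=\frac12|f|+O(\ell)$ and $\log\|\Pi\|=O(\ell)$.
\item[(b)] There is an entire matrix function $E$ with $\log^+\|E\|=\frac12\max(-f,0)+O(\ell)$ on $\C\setminus\R$.
\item[(c)] Suppose that $\Theta$ has finite order and that $f=2\delta y+o(|\lambda|)$ in every cone, with $\delta>0$. Then $[\Theta(\lambda)\zeta]\ge[\zeta]$ for all $\lambda\in\C_+$ and $\zeta\in\C^2$.
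\end{itemize}
\end{Lem}

\begin{proof}
(a) The Schwarz lemma gives, for both pairs,
\begin{equation}\label{schwarz}
1-|m_-(\lambda)|\ge1-\Bigl|\frac{\lambda-i}{\lambda+i}\Bigr|\ge e^{-\ell}.
\end{equation}
Hence $[\psi_-]=|\psi_-|^2e^{O(\ell)}$ and $|\det(\psi_-,\psi_+)|=|\psi_-||\psi_+|e^{O(\ell)}$. Since $\det\Theta=1$, we get
\begin{equation}\label{stretch}
|\Theta\psi_\mp|=|\psi_\mp|e^{\pm f/2+O(\ell)},\qquad\|\Pi\|=\|I-\Pi\|=e^{O(\ell)} .
\end{equation}
This proves (a).

(b) Let the index $0$ refer to the first pair and $1$ to the second, so that $\Pi_1\Theta=\Theta\Pi_0$. Put $M_j=i(\Pi_j-\frac12)\sigma_3$. With $B=\sm0{m_+}{m_-}0$ we have $M=\frac i2(I+B)(I-B)^{-1}$. Therefore $\Im M_j\ge0$, and $\tr\Im M_j(i)=1$. Extend $M_j$ to $\C_-$ by $M_j(\bar\lambda)=M_j(\lambda)^*$, and write
\[
M_j=A_j+B_j\lambda+\int_\R\Bigl(\frac1{\sigma-\lambda}-\frac\sigma{1+\sigma^2}\Bigr)d\rho_j(\sigma),\qquad\int_\R\frac{\tr d\rho_j}{1+\sigma^2}\le1,
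\]
where $A_j=A_j^*$, $B_j\ge0$ and $\rho_j\ge0$.

Let $\Theta_1,\Theta_2$ be entire. Then $\Theta_1M_0\Theta_2$ differs from the Cauchy integral of $\Theta_1d\rho_0\Theta_2$ over $[-r,r]$ by a function analytic across $(-r,r)$. Since $M_1(\lambda)=\Theta(\lambda)M_0(\lambda)\Theta(\bar\lambda)^*$, it follows that $d\rho_1=\Theta\,d\rho_0\Theta^*$. Consequently
\begin{equation}\label{block}
\begin{pmatrix}d\rho_1&\Theta\,d\rho_0\\d\rho_0\Theta^*&d\rho_0\end{pmatrix}\ge0,\qquad\text{and so}\quad\int_\R\frac{\|\Theta\,d\rho_0\|}{1+\sigma^2}\le2 .
\end{equation}
Define, on $\C\setminus\R$,
\[
G=\Theta\bigl(M_0-\tfrac i2\sigma_3\bigr),\qquad D=\int_\R\Bigl(\frac1{\sigma-\lambda}-\frac\sigma{1+\sigma^2}\Bigr)\Theta(\sigma)\,d\rho_0(\sigma).
\]
By the same observation, $E=G-D$ is entire. By \eqref{block}, $\|D\|\le4e^\ell$. For $\lambda\in\C_+$,
\begin{equation}\label{G}
G(\lambda)=-i\Theta(I-\Pi_0)\sigma_3,\qquad G(\bar\lambda)^*=i\Pi_0\Theta^{-1}\sigma_3=i\Theta^{-1}\Pi_1\sigma_3 .
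\end{equation}
By \eqref{stretch}, both matrices have norm $e^{-f/2+O(\ell)}$. This gives (b).

(c) By (a), (b) and the sub-mean value inequality, $E$ has finite order. In every cone and in its reflection, $G\to0$ and $D=O(|\lambda|)$. The Phragm\'en--Lindel\"of principle in the two remaining narrow sectors gives $E=O(|\lambda|)$, so $E$ is affine. Since $D(iy)=o(y)$, $E$ is constant. By \eqref{block}, the matrix
\[
\mathbb M=\begin{pmatrix}M_1(\lambda)&G(\lambda)\\G(\bar\lambda)^*&M_0(\lambda)\end{pmatrix}
\]
then has nonnegative imaginary part in $\C_+$. Take $\xi=(\sigma_3\Theta\zeta,-\sigma_3\zeta)$. From \eqref{G} we get $\mathbb M\xi=\frac i2(\Theta\zeta,\zeta)$. Hence $0\le\Im(\xi^*\mathbb M\xi)=\frac12([\Theta\zeta]-[\zeta])$.
\end{proof}

\subsection{The Lax pair}
A smooth $q$ solves NLS if and only if the equations
\begin{equation}\label{lax}
\phi_x=(-i\lambda\sigma_3+Q)\phi,\qquad\phi_t=\bigl(2i\lambda^2\sigma_3-2\lambda Q+i\sigma_3(Q^2-Q_x)\bigr)\phi
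\end{equation}
are compatible. The vector $\psi=F^{-1}\phi$ then solves the canonical system with Hamiltonian $H(\cdot,t)$, and $[\psi]=[\phi]$. We denote this system by $\bH(t)$ and call the coordinates $\phi$ the \emph{Dirac frame}. Direct computation gives
\begin{equation}\label{flux}
\partial_x[\phi]=2y|\phi|^2,\qquad\partial_t[\phi]=-8sy|\phi|^2+8y\Im(\bar q\,\bar\phi_1\phi_2),
\end{equation}
and $m=\phi_2/\phi_1$ satisfies
\begin{equation}\label{ric}
m_x=q+2i\lambda m-\bar qm^2 .
\end{equation}

Now let $q$ be a Schwartz solution. The Jost solutions solve both equations \eqref{lax} and span the Weyl lines \cite{FT}. Hence the propagator of \eqref{lax} between any two points of the $(x,t)$-plane is a link. In the coordinates $\psi$ it equals $I$ at $\lambda=0$. The left Jost solution has the form $\phi_-=e^{-i\lambda x+2i\lambda^2t}\varphi$. Here $\varphi$ is bounded and analytic in $\C_+$, continuous up to $\R$, and tends to $e_1$ as $x\to-\infty$. Put
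\[
\F(x,t)=\F(x,t,\lambda)=\log[\phi_-].
\]
The gain of the propagator is the increment of $\F$. By \eqref{flux}, $\F-2y(x-4st)$ is nonnegative and nondecreasing in $x$. Its limit at $+\infty$ is $\log|a(\lambda)|^2$, where $1/a$ is the transmission coefficient.

\begin{Lem}\label{jost}
Let $\Theta$ be the link from $(x,0)$ to $(x,t)$ for a Schwartz solution, in normalized frames, and let $f$ be its gain. Then $v=\log\|\Theta\|\ge0$ is bounded on $\R$, and
\begin{equation}\label{gain}
|f(\lambda)+8syt|\le2\Po_\lambda[v]+C\ell,\qquad\lambda\in\C_+ .
\end{equation}
\end{Lem}

\begin{proof}
Write $\varphi$ in the normalized frame at either point. Since $|\varphi_1|^2\ge[\varphi]\ge1$, the function $\log|\varphi_1|$ is bounded and harmonic. It is therefore the Poisson integral of its boundary values. By \eqref{schwarz}, $\F-2y(x-4st)=\log|\varphi_1|^2+O(\ell)$.

For real $\lambda$ we have $[\varphi]=1$, and $\Theta$ maps one $\varphi$ to a unimodular multiple of the other. Hence $v$ is bounded. Also $|\varphi_1|\le|\varphi|\le\sqrt2|\varphi_1|$, so the two boundary values of $\log|\varphi_1|$ differ by at most $v+1$.
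\end{proof}

\section{Local entropy and the phase space}\label{s3}

For a system $\bH$ and an interval $I=[\tau',\tau]$, define the \emph{local entropy}
\[
\K(I,\lambda)=\log\frac{[\psi_-(\tau)]}{[\psi_-(\tau')]}-2y|I| .
\]
It is additive in $I$, and nonnegative by \eqref{mono}. We write $\K_r(\lambda)$ for the entropy of $\{|x|\le r\}$. For a Schwartz potential, $\K(\R,\lambda)=\log|a(\lambda)|^2$ is the entropy function of \cite{BD}, and in the Dirac frame
\begin{equation}\label{dens}
\K(I,\lambda)=4y\int_I\frac{|m_-|^2}{1-|m_-|^2}\,dx .
\end{equation}

\begin{Lem}\label{harm}
Let $\Theta$ be the transfer matrix of $I$ in normalized frames. Put $\nu_I=\log|\Theta_{11}|^2\ge0$ on $\R$, and $h_I=\Po[\nu_I]$. Then $h_I=\log|\Theta_{11}|^2-2y|I|$ in $\C_+$, and
\[
\K(I,\lambda)=h_I(\lambda)+O(\ell).
\]
In particular, $\K(I,\lambda)=o(|\lambda|)$ in every cone.
\end{Lem}

\begin{proof}
By \eqref{mono}, $|\Theta_{11}|^2\ge[\Theta e_1]\ge e^{2y|I|}$. Thus $\log|\Theta_{11}|^2-2y|I|$ is a nonnegative harmonic function, continuous up to $\R$. By (C2), its Herglotz representation has no linear term.

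The matrix $\Theta$ preserves the set $\{[\zeta]>0\}$, so $|\Theta_{12}|\le|\Theta_{11}|$. If $m'$ and $m$ are the values of $m_-$ at $\tau'$ and $\tau$, then
\[
\K(I,\lambda)+2y|I|=\log|\Theta_{11}+\Theta_{12}m'|^2+\log\frac{1-|m|^2}{1-|m'|^2}.
\]
It remains to apply \eqref{schwarz}.
\end{proof}

We shall use Harnack's inequality for $h_I$. We also use the following bound, which holds for every $h=\Po[\nu]$ with $\nu\ge0$, by integration of the Poisson kernel:
\begin{equation}\label{P}
\int_{\sigma-r}^{\sigma+r}h(s+iy)\,ds\le Cr\,h(\sigma+ir),\qquad0<y\le r .
\end{equation}

We say that $\bH'$ is a \emph{$t$-evolution} of $\bH$ if there is a link $\Theta$ of finite order, from the pair of $\bH$ at a regular point $x_0$ to the pair of $\bH'$ at a regular point $x$, such that
\begin{equation}\label{evol}
\Theta(0)=I,\qquad f(\lambda)=2y(x-x_0-4st)+o(|\lambda|)\quad\text{in every cone}.
\end{equation}
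Here the pairs are taken in the original coordinates $\psi$. By Lemma~\ref{harm}, composing with transfer matrices allows us to move $x_0$ and $x$ freely.

\begin{Prop}\label{uniq}
A system has at most one $t$-evolution.
\end{Prop}

\begin{proof}
Suppose that there are two, with links $\Theta^1(x)$ and $\Theta^2(x)$ from the same point $x_0$. The link $\Theta^1(x)\Theta^2(x')^{-1}$ has gain $2y(x-x')+o(|\lambda|)$. Lemma~\ref{link}(c) gives $[\Theta^1(x)\zeta]\ge[\Theta^2(x')\zeta]$ for $x>x'$.

Let $x$ be regular for both systems. Send $x'\uparrow x$, and then exchange the two systems. We find that $U=\Theta^1(x)\Theta^2(x)^{-1}$ satisfies $U^{-1}=\sigma_3U^*\sigma_3$ in $\C_+$. The left side is analytic and the right side is antianalytic, so $U=U(0)=I$. The two systems thus have the same pair at $x$, and they coincide by (C3).
\end{proof}

For $N\ge1$ and $R\ge2$, put
\begin{equation}\label{E}
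\E_N(R)=\int_{|s|\ge R}\K_{N|s|}\Bigl(s+\frac i{|s|}\Bigr)\frac{ds}{s^2}+\int_R^\infty\K_{N\rho}(i\rho)\,\frac{\log^5\rho}{\rho^3}\,d\rho .
\end{equation}
The first term is a Szeg\H o integral in which frequency $s$ sees only the interval $|x|\le N|s|$. The second term is a mild growth condition. We let $\X$ be the set of all systems with $\E_N(2)<\infty$ for every $N$.

Systems converge \emph{weakly} if $T(x,x';\cdot)$, with values in the space of entire matrix functions, converges locally in measure as a function of $(x,x')$. They converge \emph{in $\X$} if, in addition, $\E_N(2)$ converges to its value at the limit for every $N\in\mathbb N$. This convergence is metrizable. A sequence is \emph{tight} if
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\E_N(R;\bH_n)=0\qquad\text{for every }N .
\]
Along a subsequence, weak convergence holds for all $x,x'$ in a set of full measure. The integrands in \eqref{E} then converge almost everywhere, and boundedly on compact sets. Hence a weakly convergent sequence converges in $\X$ if and only if it is tight.

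\begin{Lem}\label{comp}
Let $\bH_n$ be tight, and parametrized so that $h_n=1$ and $x_n(0)=0$. Suppose that $H_n\to H$ weak-$*$ and that $x(\tau)=\int_0^\tau\sqrt{\det H}$ tends to $\pm\infty$ as $\tau\to\pm\infty$. Then $\bH_n\to(H,x)$ in $\X$. The assumption on $x$ holds if, for each $r$, the $\tau$-length of $\{|x_n|\le r\}$ is bounded in $n$.
\end{Lem}

\begin{proof}
Concavity of $\sqrt{\det}$ gives $\limsup|x_n(\tau)|\le|x(\tau)|$, which implies the last assertion. We prove the opposite inequality for, say, $\tau>0$.

Apply Lemma~\ref{harm} to $I=[0,\tau]$, and write $\nu^n$, $h^n$ for the resulting functions. The Weyl lines converge, so the normalized frames can be chosen to converge. Hence the $\nu^n$ are locally bounded, uniformly in $n$. For $R\ge\tau+2$,
\[
\int_{|s|\ge2R}\frac{\nu^n}{s^2}\,ds\le C\int_{|s|\ge R}h^n\Bigl(s+\frac i{|s|}\Bigr)\frac{ds}{s^2}\le C\E_1(R;\bH_n)+C\frac{\log R}R .
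\]
By tightness, $\limsup_nh^n(iy)=o(y)$ as $y\to\infty$. On the other hand,
\[
2yx(\tau)\le\log|\Theta_{11}(iy)|^2=\lim_n\bigl(2yx_n(\tau)+h^n(iy)\bigr).
\]
Thus $x_n(\tau)\to x(\tau)$. The inverse functions converge at all regular values, and weak convergence follows from (C3).
\end{proof}

Integration of the Poisson kernel gives a simple test for tightness. If $\nu\ge0$ and $\K_r(\lambda)\le\Po_\lambda[\nu]+C\ell$ for all $r$, then
\begin{equation}\label{test}
\E_N(R)\le C\int_\R\frac{\nu(s)\,ds}{R^2+s^2}+C\frac{\log R}R .
\end{equation}

\begin{Lem}\label{ex}
In both cases of Theorem~\ref{t2}, the initial systems converge in $\X$.
\end{Lem}

\begin{proof}
In both cases $H_n(\cdot,0)$ converges in $L^1_{\rm loc}$, so only tightness has to be checked. We drop the index $n$.

(a) Let $y\ge1$. By (C1), there is $x'\in[-r-1/y,-r]$ with $|\phi_-(x')|^2\le[\phi_-(-r)]$. Also $\partial_x\log|\phi|^2\le2\sqrt{y^2+|q|^2}\le2y+|q|^2/y$. Hence
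\[
\K_r(iy)\le2+\frac1y\int_{|x|\le r+1}|q|^2dx .
\]
This bounds the second term in \eqref{E} by $C_N(1+\|q/\jx\|_2^2)R^{-1/2}$. By Lemma~\ref{harm}, Harnack's inequality and \eqref{P}, the part $\rho\le|s|\le2\rho$ of the first term is at most $C\rho^{-1}(\K_{2N\rho}(2i\rho)+\log\rho)$. Summing over $\rho=2^jR$, we bound the first term by
\[
C_N\int_\R\frac{|q|^2}{R^2+x^2}\,dx+C\frac{\log R}R .
\]
These bounds give tightness.

(b) The function $\K(\R,\lambda)=\log|a(\lambda)|^2$ is the Poisson integral of a nonnegative function. By \eqref{test}, $\E_N(R)\le CR^{-1}(\K(\R,iR)+\log R)$. It is proved in \cite[Section 3]{BD} that $\K(\R,i)\le C\widetilde\K(H)$. Since $\det H=1$,
\[
\det\int_IH\,dx-|I|^2=-\frac12\iint_{I\times I}\det\bigl(H(x)-H(x')\bigr)\,dx\,dx' .
\]
Applying these two facts to $H(\cdot/R)$, we get
\[
R^{-1}\K(\R,iR)\le C\sup_{|\delta|\le2/R}\|H(\cdot+\delta)-H\|_{L^2}^2 .
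\]
The right side tends to $0$ as $R\to\infty$, uniformly along the sequence.
\end{proof}

The next lemma is proved in the Appendix.

\begin{Lem}\label{dense}
The systems of Schwartz potentials are dense in $\X$. Every $H$ with $\det H=1$ that satisfies \eqref{Kt} belongs to $\X$.
\end{Lem}

\section{Proof of Theorems \ref{t2} and \ref{t3}}

The argument rests on the following a priori estimate, which we prove in Section~\ref{s5}. Entropies without a time argument refer to $t=0$.

\begin{Thm}\label{apr}
Given $N,t_0\ge1$, there are $N'$ and $R_*$ with the following property. Let $q$ be a Schwartz solution with $\E_{N'}(R_0/2)\le1$ for some $R_0\ge R_*$. Let $R\ge R_0$, $|x|\le NR$ and $|t|\le t_0$. Then the link $\Theta$ from $(x,0)$ to $(x,t)$, in normalized frames, satisfies
\begin{align}
\log\|\Theta(s+iy)\|&\le C\K_{N'|s|}\bigl(s+\tfrac i{|s|}\bigr)+Ct_0\log|s|,\qquad|s|\ge\tfrac R2,\ |y|\le\tfrac1{|s|},\label{a1}\\
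\log\|\Theta(\lambda)\|&\le Ct_0(R+|\lambda|)^2,\qquad\lambda\in\C .\label{a2}
\end{align}
Moreover,
\begin{equation}\label{a3}
\E_N(R;\bH(t))\le C\E_{N'}(R)+Ct_0R^{-1/2}.
\end{equation}
\end{Thm}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\bH_n$ be systems of Schwartz potentials with $\bH_n\to\bH$ in $\X$, and let $t_n\to t$. We claim that $\bH_n(t_n)$ converges in $\X$ to a $t$-evolution of $\bH$. By Proposition~\ref{uniq}, it suffices to prove this along a subsequence.

We may assume that $T_n(x,x')\to T(x,x')$ for all $x,x'$ in a set $\Omega$ of full measure that consists of regular points. Fix $x\in\Omega$, and let $\Theta_n$ be the link from $(x,0)$ to $(x,t_n)$ in normalized frames. Let $g_n\in SU(1,1)$ pass from the coordinates $\psi$ to the normalized frame at $(x,0)$. The Weyl lines converge, so the $g_n$ are bounded. In the coordinates $\psi$, the link equals $I$ at $\lambda=0$, so it is
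\[
\widehat\Theta_n(x;\lambda)=g_n^{-1}\Theta_n(0)^{-1}\Theta_n(\lambda)g_n .
\]
By tightness, Theorem~\ref{apr} applies for large $n$. By \eqref{a2}, $\widehat\Theta_n(x;\cdot)$ is locally bounded, uniformly in $n$. The same is then true of the transfer matrices at time $t_n$, which equal $\widehat\Theta_n(x)T_n(x,x')\widehat\Theta_n(x')^{-1}$. Their derivatives at $\lambda=0$ are $-i\sigma_3\int_{x'}^xH_n(\cdot,t_n)$, so these integrals are bounded.

The sequence $\bH_n(t_n)$ is tight by \eqref{a3}. By (C3) and Lemma~\ref{comp}, a subsequence converges in $\X$ to some $\bH'$, with convergence of transfer matrices at all regular points.

Choose $x\in\Omega$ regular for $\bH'$. Passing to a further subsequence, we may assume that $g_n$ and $\Theta_n$ converge. The limit of $\widehat\Theta_n$ is a link from $\bH$ to $\bH'$. It has order at most $2$ and equals $I$ at $0$. By \eqref{a1}, \eqref{a2} and tightness, the functions $\log\|\Theta_n(s)\|/(1+s^2)$ converge in $L^1(\R)$. Hence \eqref{gain} passes to the limit, with a Poisson integrable $v$. Since $\Po_\lambda[v]=o(|\lambda|)$ in cones, this is \eqref{evol}. The claim is proved.

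Using Lemma~\ref{dense}, define $\Phi_t\bH$ as this limit. Let now $\bH_n\to\bH$ be any convergent sequence in $\X$, and let $t_n\to t$. Choose systems $\bH_n'$ of Schwartz potentials so that the distances from $\bH'_n$ to $\bH_n$, and from $\Phi_{t_n}\bH'_n$ to $\Phi_{t_n}\bH_n$, tend to $0$. The claim gives $\Phi_{t_n}\bH_n\to\Phi_t\bH$. Thus $\Phi$ is continuous, and the group law extends by density. The last assertion of the theorem follows from Lemmas~\ref{ex} and~\ref{dense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma~\ref{ex} and Theorem~\ref{t3}, $\bH_n(t)$ converges in $\X$ to a limit determined by $t$ and the limiting datum. Part 3 of the Appendix shows that this implies convergence in measure.
\end{proof}

\section{Finite speed of propagation}\label{s5}

In this section we prove Theorem~\ref{apr}. Fix $x$ and $|t|\le t_0$. Let $\Theta$, $f$ and $v$ be as in Lemma~\ref{jost}, and put
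\[
\Lambda(R)=\int_\R\frac{v(s)\,ds}{R^2+s^2}=\frac\pi R\,\Po_{iR}[v].
\]
All scales $R$ are assumed to exceed a large absolute constant. We call $R$ \emph{good} if $\Lambda(R)\le R/\log^4R$.

\begin{Lem}\label{sand}
There is an absolute constant $C_0$ with the following property. If $R$ is good and $X=C_0t_0R$, then for $|\lambda|\le R$,
\begin{equation}\label{sw}
\F(x-X,0)-C(\ell+\log R)\le\F(x,t)\le\F(x+X,0)+C(\ell+\log R).
\end{equation}
\end{Lem}

\begin{proof}
Put $u=\F(x,t)-\F(x+X,0)$. The link from $(x,t)$ to $(x+X,0)$ has gain $-u$. By Lemma~\ref{link}(b), there is a subharmonic function $U\ge0$ on $\C$ with $U=\frac12\max(u,0)+O(\ell)$.

We have $\F(x+X,0)\ge\F(x,0)+2yX$. Together with \eqref{gain}, this gives
\[
u\le32t_0Ry-2yX+2\Po_\lambda[v]+C\ell,\qquad|\lambda|\le4R,\quad y>0 .
\]
Let $\theta=1/\log^2R$. If $|\lambda|\le4R$ and $y\ge\theta R$, then $\Po_\lambda[v]\le Cy\theta^{-2}\Lambda(R)\le CyR$. Choosing $C_0$ large, we obtain in the disc $|\lambda|\le4R$
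\[
U\le C\log R\quad\text{for }|y|\ge\theta R,\qquad U\le\Po_\lambda[v]+C\ell\quad\text{for }y\ne0 .
\]
By \eqref{P}, the second bound shows that the area integral of $U$ over this disc is at most $CR^3\Lambda(R)+CR^2\log R$. Therefore $U\le CR^2$ for $|\lambda|\le3R$.

Consider the rectangle $|s|\le2R$, $|y|\le\theta R$. On its boundary, and hence inside it,
\[
U\le C\log R+CR^2\,\frac{\Re\cosh(\lambda/(\theta R))}{\cosh(2/\theta)} .
\]
For $|s|\le R$, the last term is at most $CR^2e^{-\log^2R}\le C$. Thus $U\le C\log R$ on the whole disc $|\lambda|\le R$, which gives the upper bound in \eqref{sw}. The lower bound follows in the same way from $u=\F(x-X,0)-\F(x,t)$.
\end{proof}

Put $N'=2N+2C_0t_0$.

\begin{Lem}\label{boot}
Suppose that $|x|\le NR$ and that all scales $R'\ge R$ are good. Then \eqref{a1} holds, and
\begin{equation}\label{Lam}
R\Lambda(R)\le C\K_{N'R}(iR)+CR\,\E_{N'}(R/2)+Ct_0\log R .
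\end{equation}
\end{Lem}

\begin{proof}
Let $R'\ge R$, $X=C_0t_0R'$ and $I=[x-X,x+X]$. The value $\F(x,0)$ lies between $\F(x-X,0)$ and $\F(x+X,0)$. By \eqref{sw} at scale $R'$, $|f|\le\K(I,\lambda)+4X|y|+C(\ell+\log R')$. Lemmas~\ref{link}(a) and~\ref{harm} now give
\begin{equation}\label{Th}
\log\|\Theta(\lambda)\|\le h_I(\lambda)+2X|y|+C(\ell+\log R'),\qquad|\lambda|\le R' .
\end{equation}

Let $|s|\ge R/2$ and take $R'=2|s|$. Then $I\subset[-N'|s|,N'|s|]$. By \eqref{P} and Harnack's inequality, the area mean of the right side of \eqref{Th} over the disc $|\lambda-s|\le2/|s|$ is at most $Ch_I(s+i/|s|)+Ct_0\log|s|$. Since $\log\|\Theta\|$ is subharmonic and nonnegative, \eqref{a1} follows. In particular,
\[
\int_{|s|\ge R/2}\frac v{s^2}\,ds\le C\E_{N'}(R/2)+Ct_0\frac{\log R}R .
\]

Next take $R'=R$. Average \eqref{Th} over the discs of radius $1/R$ centered at real points $|s|\le R/2$, and integrate in $s$. By \eqref{P},
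\[
\int_{|s|\le R/2}v\,ds\le CR\bigl(h_I(iR)+t_0\log R\bigr)\le CR\bigl(\K_{N'R}(iR)+t_0\log R\bigr).
\]
The last two displays prove \eqref{Lam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apr}]
Let $R\ge R_0$. By Lemma~\ref{harm} and Harnack's inequality, $\K_{N'R}(iR)\le C\K_{N'\rho}(i\rho)+C\log R$ for $R\le\rho\le2R$. Since $\E_{N'}(R)\le1$, we get $\K_{N'R}(iR)\le CR^2/\log^5R$. Therefore \eqref{Lam} implies
\[
\Lambda(R)\le\frac{CR}{\log^5R}+Ct_0<\frac R{\log^4R},
\]
provided that $R_*$ is large enough.

All sufficiently large scales are good because $v$ is bounded, and $\Lambda$ is continuous. The strict inequality above shows, by a continuity argument, that every $R\ge\max(R_0,|x|/N)$ is good. This proves \eqref{a1}, \eqref{sw} and \eqref{Lam} at all these scales.

By Lemma~\ref{link}(a) and \eqref{gain}, $\log\|\Theta\|\le4t_0|sy|+\Po_\lambda[v]+C\ell$. Average this over the disc of radius $r=R+|\lambda|$ centered at $\lambda$. By \eqref{P}, the mean of $\Po[v]$ is at most $Cr\Lambda(r)\le Cr^2$. This gives \eqref{a2}.

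Finally, apply \eqref{sw} at the points $x=\pm N|s|$, at scale $2|s|$ and with $\lambda=s+i/|s|$. Since $Xy=2C_0t_0$, we obtain
\[
\K_{N|s|}(\lambda;\bH(t))\le\K_{N'|s|}(\lambda)+Ct_0\log|s|,\qquad|s|\ge R .
\]
Similarly, \eqref{gain} and \eqref{Lam} at the points $x=\pm N\rho$ give
\[
\K_{N\rho}(i\rho;\bH(t))\le C\K_{N'\rho}(i\rho)+Ct_0\rho,\qquad\rho\ge R .
\]
Inserting these two bounds into \eqref{E} yields \eqref{a3}.
\end{proof}

\section{Smooth data and the proof of Theorem \ref{t1}}\label{s6}

In this section, constants may depend on $t_0$, on $\beta$, on the numbers $C_j$ in \eqref{sym}, and on the order $k$ introduced below. The functions $m_\pm$ are taken in the Dirac frame.

\subsection{Uniqueness}

\begin{Lem}\label{class}
Two smooth solutions of \eqref{nls} on $\R\times[0,t_0]$ that are $O(\jx)$ and have the same initial datum coincide. The same holds for negative times.
\end{Lem}

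\begin{proof}
Let $q$ be such a solution. By \eqref{flux}, $|\partial_t[\phi]|\le(4|s|+C\jx)\,\partial_x[\phi]$ for $y>0$. So $[\phi]$ is nondecreasing in the direction of increasing $x$ along the curves $dx/dt=\pm(4|s|+C\jx)$. Every point of the strip is joined to the line $t=0$ by two such curves, one from each side. Hence, if $[\phi]$ has a fixed sign at $t=0$, it keeps that sign. By (C1), the propagator from $(0,0)$ to $(0,t)$ is a link. It has order at most $2$.

From \eqref{ric} we get $\partial_x|m_-|\le-2y|m_-|+2|q|$, so $m_-(0,t,\lambda)=O(1/y)$ as $y\to\infty$. By \eqref{flux}, the gain is $-8syt+O(1)$ in every cone. Thus $\bH(t)$ is the $t$-evolution of $\bH(0)$.

By Proposition~\ref{uniq}, two solutions satisfy $\tilde q=c(t)q$ with $|c|=1$. At times when $q(\cdot,t)\not\equiv0$, the equation gives $c'=0$. If $q(\cdot,t)\equiv0$ at some time, the same argument, started from that time and with the zero solution, shows that $q\equiv0\equiv\tilde q$.
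\end{proof}

\subsection{Weyl functions near the real axis}
Equation \eqref{ric} has the formal solution $\sum_{j\ge1}\mu_j\lambda^{-j}$, where
\begin{equation}\label{rec}
2i\mu_1=-q,\qquad2i\mu_{j+1}=\partial_x\mu_j+\bar q\sum_{l=1}^{j-1}\mu_l\mu_{j-l}.
\end{equation}
Put $m_-^{(k)}=\sum_{j\le k}\mu_j\lambda^{-j}$ and $m_+^{(k)}=\sum_{j\le k}\bar\mu_j\lambda^{-j}$. Fix $\eta\in(0,1)$ with $\beta(1+\eta)\le1-\eta$.

\begin{Lem}\label{wkb}
Let $q$ satisfy \eqref{sym} and let $k>3/\eta$. If $|\lambda|$ is large, $y\ge1/(2|\lambda|)$ and $|x|\le|\lambda|^{1+\eta}$, then
\[
|m_\pm^{(k)}|\le C|\lambda|^{-\eta},\qquad|m_\pm-m_\pm^{(k)}|\le C|\lambda|^{2-\eta k}.
\]
\end{Lem}

\begin{proof}
The reflection $q(x)\mapsto-\bar q(-x)$ exchanges the signs, so we treat $m_-$. Put $L=|\lambda|^{1+\eta}$. By \eqref{rec}, $|\mu_j|\le C\jx^{\beta j}\le C|\lambda|^{(1-\eta)j}$ on $[-2L,2L]$. This gives the first bound. It also shows that $m_-^{(k)}$ solves \eqref{ric} on this interval up to an error $\varrho$ with $|\varrho|\le C|\lambda|^{1-\eta k}\le y$.

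The vector $\hat\phi=(1,m_-^{(k)})\exp\int(-i\lambda+\bar qm_-^{(k)})\,dx$ solves the first equation in \eqref{lax} up to the error $(0,\varrho\hat\phi_1)$. Hence $\partial_x[\hat\phi]\ge y[\hat\phi]$. Since $|m_-^{(k)}|\le\frac12$, it follows that
\[
|\hat\phi(x')|\le2e^{-y(x-x')/2}|\hat\phi(x)|,\qquad x-L\le x'\le x .
\]
Let $\phi$ be the left Weyl solution. By (C1), $2y\int_{-\infty}^x|\phi|^2\le|\phi_1(x)|^2$. In particular, $|\phi(x')|\le(2y)^{-1/2}|\phi_1(x)|$ for some $x'\in[x-L,x-L+1]$.

The determinant $\det(\hat\phi,\phi)=\hat\phi_1\phi_1(m_--m_-^{(k)})$ has derivative $-\varrho\hat\phi_1\phi_1$. Integrating from $x'$ to $x$ and using the Cauchy--Schwarz inequality, we get
\[
|m_--m_-^{(k)}|\le Cy^{-1/2}e^{-y(L-1)/2}+Cy^{-1}\sup|\varrho|\le C|\lambda|^{2-\eta k}.\qedhere
\]
\end{proof}

Extend the projection \eqref{Pi} to $\C_-$ by $\Pi(\bar\lambda)=\sigma_3\Pi(\lambda)^*\sigma_3$. It keeps the form \eqref{Pi} there, with $m_\pm(\lambda)$ replaced by $\overline{m_\mp(\bar\lambda)}$. Links conjugate the projections in both half-planes. Let $\Pi^{(k)}$ be given by \eqref{Pi} with $m_\pm^{(k)}$ in place of $m_\pm$. For $|\lambda|^{1+\eta}\ge|x|$ and $|\lambda|$ large, it is bounded and analytic, \emph{including on the real axis}. By Lemma~\ref{wkb},
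\begin{equation}\label{close}
\|\Pi-\Pi^{(k)}\|\le C|\lambda|^{2-\eta k},\qquad|y|\ge1/(2|\lambda|).
\end{equation}

\subsection{Proof of Theorem \ref{t1}}
Put $\beta'=1/(1+\eta)$. It suffices to prove the derivative bounds of the theorem for Schwartz solutions, with constants that depend only on $j$, $t_0$ and the constants in \eqref{sym}. Indeed, the data $\omega(x/n)q_0(x)$, where $\omega$ is a smooth cutoff equal to $1$ near $0$, satisfy \eqref{sym} uniformly. Time derivatives are controlled by the equation. So a subsequence of the corresponding solutions converges in $C^\infty_{\rm loc}(\R^2)$. Uniqueness is Lemma~\ref{class}, and the datum $q_0=x$ is treated in the Appendix.

Let $q$ be a Schwartz solution whose datum satisfies \eqref{sym}. Fix an integer $J$, a large $k$, and a point $(x,t)$ with $|t|\le t_0$. Put $R=C_*\jx^{\beta'}$, where $C_*$ is large depending on $k$. We show that $\partial_x^{j-1}q(x,t)=O(R^j)$ for $1\le j\le J$.

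\smallskip
\noindent{\bf 1. The link is polynomially bounded near $\R$.}
Let $N'$ correspond to $N=1$ in Theorem~\ref{apr}. For $|\lambda|\ge R/2$ we have $|x|+N'|\lambda|\le|\lambda|^{1+\eta}$. Translate the datum so that $x$ becomes the origin. By \eqref{dens} and Lemma~\ref{wkb}, the translated datum satisfies
\[
\K_{N'|s|}(s+i/|s|)\le1,\qquad\K_{N'\rho}(i\rho)\le C\rho^{2-2\eta}\qquad\text{for }|s|,\rho\ge R/2 .
\]
Hence $\E_{N'}(R/2)\le1$. By \eqref{a1}, the link $\Theta$ from $(x,0)$ to $(x,t)$, in normalized frames, satisfies
\[
\|\Theta(\lambda)\|\le|\lambda|^{Ct_0}\qquad\text{for }|\lambda|\ge R,\ |y|\le1/|\lambda| .
\]
The exponent does not depend on $k$.

Let $g_0,g_t\in SU(1,1)$ pass from the Dirac frames at $(x,0)$ and $(x,t)$ to the normalized ones. At $\lambda=i$ and time $0$ we have $[\phi_-(x)]\ge2\int_{x-1/R}^x|\phi_-|^2\ge|\phi_-(x)|^2/(CR)$, because $|q_0|\le R$ on $[x-1,x]$. Therefore $\|g_0\|^2\le CR$.

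\smallskip
\noindent{\bf 2. Continuation across $\R$.}
Let $\Pi_0$ and $\Pi_t$ be the projections at the two points, in the Dirac frames. Let $\chi=\chi_0(|\lambda|y)$, where $\chi_0$ is smooth, equals $1$ on $[-\frac12,\frac12]$, and vanishes outside $[-1,1]$. For $|\lambda|\ge R$, define
\[
Y=\chi\,\Theta g_0\Pi^{(k)}(\Theta g_0)^{-1}+(1-\chi)\,g_t\Pi_tg_t^{-1}.
\]
This function is smooth. Since $g_t\Pi_tg_t^{-1}=\Theta g_0\Pi_0(\Theta g_0)^{-1}$, we have
\[
\bar\partial Y=\bar\partial\chi\cdot\Theta g_0(\Pi^{(k)}-\Pi_0)(\Theta g_0)^{-1}.
\]
By Step 1, Lemma~\ref{link}(a) and \eqref{close}, there is $A$, independent of $k$, such that
\[
\|Y\|\le|\lambda|^A,\qquad\|\bar\partial Y\|\le|\lambda|^{A-\eta k}.
\]

Let $Z(\lambda)=\frac1\pi\iint_{|\zeta|\ge R}\bar\partial Y(\zeta)(\lambda-\zeta)^{-1}d^2\zeta$. Its supremum is $O(R^{A+J+2-\eta k})$. So are the first $J$ coefficients of its expansion in powers of $1/\lambda$ along the imaginary axis.

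The function $Y-Z$ is analytic for $|\lambda|>R$ and has polynomial growth. By Lemma~\ref{wkb}, applied to the Schwartz function $q(\cdot,t)$, it tends to $g_t\diag(1,0)g_t^{-1}$ along the imaginary axis. Hence it is analytic at infinity and bounded by $2R^A$. In particular, $\|g_t\|^2\le4R^A$.

Put $W=g_t^{-1}(Y-Z)g_t$. It is analytic in $\{R<|\lambda|\le\infty\}$, and for large $k$,
\[
W(\infty)=\diag(1,0),\qquad\|W\|\le8R^{2A},\qquad\|W-\Pi_t\|\le\tfrac14\quad\text{for }|y|\ge1/R .
\]

\smallskip
\noindent{\bf 3. Removing the polynomial loss.}
Formula \eqref{Pi} shows that $\Re(\Pi_t)_{11}\ge\frac12$ and $\|\Pi_t\|\le2|(\Pi_t)_{11}|$. So $\Re W_{11}\ge\frac14$ outside the strip $|y|<1/R$. Inside the strip we use the maximum principle with the barriers $CR^{2A}\Re e^{-R(\pm\lambda-R)}$. It gives $\Re W_{11}>0$ for all $|\lambda|\ge2R$.

Since $W_{11}(\infty)=1$, the Herglotz representation yields $|W_{11}|\le5$ for $|\lambda|\ge3R$. Hence $\|W\|\le11$ there, outside the strip. The same barriers give $\|W\|\le12$ for all $|\lambda|\ge4R$.

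By Cauchy's estimates, the $j$th Laurent coefficient of $W$ is $O(R^j)$. Therefore the coefficient of $\lambda^{-j}$ in the expansion of $\Pi_t=W+g_t^{-1}Zg_t$ along the imaginary axis is $O(R^j)$ for $j\le J$. The same holds for $m_-=(\Pi_t)_{21}/(\Pi_t)_{11}$. By Lemma~\ref{wkb}, the coefficients of $m_-$ are $\mu_j(x,t)$.

Finally, by \eqref{rec}, $\mu_j$ is a nonzero multiple of $\partial_x^{j-1}q$ plus a polynomial in lower derivatives of $q$ and $\bar q$. This polynomial is homogeneous of weight $j$ if $\partial_x^lq$ is given weight $l+1$. Induction gives $\partial_x^{j-1}q(x,t)=O(R^j)$, as required. \qed

\section{Appendix}

{\bf 1.} We show that linear growth leads to blow-up. Let $b$ and $c$ be real functions of $t$. The function $q=b(t)\,x\,e^{ic(t)x^2}$ solves NLS if
\[
b'=-6bc,\qquad c'=-4c^2-2b^2 .
\]
Take $b(0)=1$ and $c(0)=0$. Then $c<0$ for $t>0$ and $c'\le-4c^2$, so $c\to-\infty$ at a finite time $t_*$. If the increasing function $b$ stayed bounded, we would have $c\sim-1/(4(t_*-t))$. Then $\log b=-6\int c\to\infty$, a contradiction. Thus $|q(x,t)|\to\infty$ as $t\uparrow t_*$ for every $x\ne0$.

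By Lemma~\ref{class}, a global smooth solution with $q_0=x$ and at most linear growth would coincide with $q$ for $0\le t<t_*$. This is impossible.

\medskip
{\bf 2.} We prove Lemma~\ref{dense}. Take a point with $x=0$ and use the normalized frame there. Call a system \emph{Szeg\H o} if both functions $\nu_\pm=-\log(1-|m_\pm|^2)$ are Poisson integrable on $\R$. By \cite[Theorem 1.2]{BD2}, applied to each half-line, a Hamiltonian with $\det H=1$ is Szeg\H o if \eqref{Kt} holds.

\emph{Szeg\H o systems belong to $\X$.} Let the interval $I$ end at our point, let $\Theta$ be as in Lemma~\ref{harm}, and let $m'$ be $m_-$ at the other end. On $\R$, $\Theta$ preserves $[\,\cdot\,]$, so almost everywhere
\[
\nu_-\ge\nu_I+\log\Bigl|1+\frac{\Theta_{12}}{\Theta_{11}}m'\Bigr|^2 .
\]
The function under the modulus has positive real part and is therefore outer. By \eqref{schwarz}, its modulus in $\C_+$ is at least $e^{-\ell}$. Hence $h_I\le\Po[\nu_-]+2\ell$.

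If $I$ starts at our point, we argue in the same way with $\nu_+$ and $1-(\Theta_{21}/\Theta_{11})m_+'$, where $m_+'$ is taken at the other end. Here $\Theta_{21}/\Theta_{11}$ is contractive and vanishes at $i$. We obtain
\begin{equation}\label{sz}
\K_r(\lambda)\le\Po_\lambda[\nu_++\nu_-]+C\ell ,
\end{equation}
and \eqref{test} applies.

\emph{Szeg\H o systems are limits of Schwartz potentials.} Put $m_\pm^n=m_\pm\cdot in/(\lambda+in)$. The corresponding functions $\nu^n_\pm$ are integrable on $\R$ and do not exceed $\nu_\pm$. By \cite[Theorem 12.11]{De}, every contractive analytic $m$ on $\C_+$ with $\log(1-|m|^2)\in L^1(\R)$ is the Weyl function of a half-line potential in $L^2$. For the passage from Krein systems to Dirac operators, see \cite[Section 2]{BD}.

So $m_\pm^n$ is the pair of some $q_n\in L^2(\R)$, where $F_n(0)$ is the fixed normalized frame. These systems are tight by \eqref{sz} and \eqref{test}. They converge in $\X$ to the given system by (C3) and Lemma~\ref{comp}. Each of them is a limit of Schwartz potentials by the proof of Lemma~\ref{ex}(a).

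\emph{Every $\bH\in\X$ is a limit of Szeg\H o systems.} Choose $r_n\to\infty$ such that $\pm r_n$ are regular. Let $g_\pm$ be the normalizing matrices at $\pm r_n$. Replace $H$ beyond these points by the constants $g_\pm^*g_\pm$.

This does not change the normalized frames on $[-r_n,r_n]$. The added pieces have transfer matrices $e^{-i\lambda|I|\sigma_3}$ in normalized frames. By Lemma~\ref{harm}, the local entropies of the new system exceed those of $\bH$ by at most $C\ell$. So the new systems are tight, and they clearly converge weakly to $\bH$. They are Szeg\H o because their functions $\nu_\pm$ equal $\nu_I$ for the two halves $I$ of $[-r_n,r_n]$. \qed

\medskip
{\bf 3.} Let $\det H_n=1$, and suppose that the corresponding systems converge weakly to a system $\bH$. We show that $H_n$ converges in measure on bounded intervals. We may pass to a subsequence along which the transfer matrices converge for almost all $x,x'$.

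Let $\Gamma$ be the image of the measure $H\,d\tau$ under the map $\tau\mapsto x$. The set where $\det H=0$ is carried to a Lebesgue null set. Hence the absolutely continuous part of $\Gamma$ has density $\widehat H=H/\sqrt{\det H}$, whose determinant is $1$. Differentiating the transfer matrices at $\lambda=0$ gives $\int_{x'}^xH_n\to\Gamma([x',x])$ for almost all $x,x'$.

At almost every $x_0$, the function $\widehat H$ is approximately continuous and the derivative of $\Gamma$ equals $\widehat H(x_0)$. At such a point,
\[
\lim_{r\to0}\lim_{n\to\infty}\frac1{2r}\int_{x_0-r}^{x_0+r}\Bigl(\tr\bigl(\widehat H(x_0)^{-1}H_n\bigr)-2\Bigr)dx=0,
\]
where $r$ avoids a null set. The integrand is nonnegative, and it is small only when $H_n$ is close to $\widehat H(x_0)$. A Vitali covering by such intervals shows that $H_n\to\widehat H$ in measure. \qed

\end{document}
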